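\documentclass[11pt]{amsart}
\usepackage[a4paper,centering,left=3.2cm,right=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\eig}{eig}
\DeclareMathOperator{\diam}{diam}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}
\title{Babai's conjecture for three random generators}
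\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that three uniformly random elements of a non-abelian finite simple group $\Gamma$ give a Cayley graph of diameter at most $(\log|\Gamma|)^C$, with probability tending to $1$ as $|\Gamma|\to\infty$. The constant $C$ is absolute. For classical groups, the earlier bounds of this shape required either the rank or the size of the field to be bounded.

Over large fields, the main tool is a dimensional estimate for balls in two random generators, valid at a radius polynomial in the rank and in $\log q$. Over small fields, we use words in one generator whose coefficients are powers of another.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given elements $x_1,\dots,x_j$ of a group, write
\[S(x_1,\dots,x_j)=\{1,x_1^{\pm1},\dots,x_j^{\pm1}\},\]
and let $S^k$ be the set of products of $k$ elements of $S$. For a finite group $\Gamma$, the \emph{diameter} $\diam(\Gamma,S)$ is the least $k$ with $S^k=\Gamma$. Babai's conjecture \cite{BS92} predicts that
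\begin{equation}\label{eq:babai}
\diam(\Gamma,S)\leq(\log|\Gamma|)^C
\end{equation}
for every non-abelian finite simple group and every generating set, with $C$ absolute. Our subject is \eqref{eq:babai} for a bounded number of generators chosen at random.

\subsection{Context: Diameters of finite simple groups}

\subsubsection{Arbitrary generators}
After Helfgott's work on $\SL_2$ \cite{Hel08}, the conjecture was proved for groups of Lie type of bounded rank in \cite{BGT11} and \cite{PS16}. Both proofs depend on \emph{dimensional estimates}, which go back to Larsen and Pink \cite{LP11}: a slowly growing set is distributed among subvarieties as their dimensions suggest.

Bajpai, Dona and Helfgott \cite{BDH23} made the general estimate explicit in the rank $r$. Their word lengths are exponential in a power of $r$, and the resulting exponent in \eqref{eq:babai} is $O(r^2\log r)$, with a large multiplicative constant; see also \cite{BDH21}. For a classical group of dimension $n$ over $\Fq$ there is also the bound $q^{O(n\log^2n)}$ of \cite{HMPQ19}, which improves on \cite{BY17}. A recent account of the conjecture is in \cite{EMST26}.

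\subsubsection{Random generators}
For alternating groups, \eqref{eq:babai} holds for almost all pairs by Babai and Hayes \cite{BH05}; the exponent was improved in \cite{HSZ15}. In bounded rank, random pairs even give expanders \cite{BGGT15}.

For classical groups of large dimension $n$, Eberhard and Jezernik \cite{EJ22} obtained the bound $q^2n^{O(1)}$ for $q^{O(1)}$ random generators. They also treated three random generators of $\SL_n(p)$, for bounded primes $p$. Eberhard \cite{Ebe24} extended the latter result to $\SL_n(q)$, $\SU_n(q)$ and $\Sp_n(q)$, with the bound $n^{O(\log q)}$. This has the shape \eqref{eq:babai} only when $q$ is bounded. These results leave open the case in which $n$ and $q$ both grow.

\subsection{Results. Uniformity in the rank and in the field}

\begin{theorem}\label{th:main}
There is an absolute constant $C$ with the following property. Let $\Gamma$ be a non-abelian finite simple group, and let $x,y,z$ be independent uniformly random elements of $\Gamma$. Then
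\[\diam(\Gamma,S(x,y,z))\leq(\log|\Gamma|)^C\]
with probability tending to $1$ as $|\Gamma|\to\infty$.
\end{theorem}

When $q$ exceeds a fixed power of $n$, we get the bound $O(n^6\log^2q)$, which is $O(\log^3|\Gamma|)$; see Theorem~\ref{th:classical}. That range rests on the following estimate. Here $G$ is a quasisimple classical group of dimension $n$ over $\Fq$, and $\bG$ is the corresponding algebraic group (\S\ref{ss:groups}). A function on $\bG$ has \emph{degree at most $D$} if it is a polynomial of degree at most $D$ in the entries of $g$ and $g^{-1}$.

\begin{theorem}\label{th:dim}
Let $0<\varepsilon<1$, let $n$ be large in terms of $\varepsilon$, and let $q\geq n^{40/\varepsilon}$. Put $k=n^2\lceil4n^2\log q\rceil$. Let $x,y$ be independent and uniform in $G$, and let $A=S(x,y)^k$. With probability at least $1-q^{-\varepsilon/4}$, we have
\begin{equation}\label{eq:dim}
|f(A)|\geq q^{(1-\varepsilon)\dim\overline{f(\bG)}}
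\end{equation}
simultaneously for all morphisms $f$ from $\bG$ to an affine space whose coordinates have degree at most $1$.
\end{theorem}

\smallskip
\emph{Remarks on the statement.}
Theorem~\ref{th:main} covers all types, orthogonal groups included, with no relation assumed between $n$ and $q$. It implies the same bound for any larger number of random generators. We do not obtain it for two generators; see \S\ref{se:concl}. The value of $C$ that comes out of the small-field case is very large, and we have not tried to reduce it.

\smallskip
\emph{Remarks on the method of proof.}
As in \cite{BH05} and \cite{EJ22}, we find a short word $g\neq1$ with a very large fixed space, reach all conjugates of $g$, and write every element as a product of these. For large $q$ we take one step from \cite{BDH23}: raising the dimension by multiplying conjugates of a subvariety (Lemma~\ref{le:param}). Like that paper, we also escape from subvarieties with explicit control of degrees, and count points along fibres. In the final estimate of \cite{BDH23}, the word lengths are too large for us. There are four main points.

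(a) A generic pair escapes from every hypersurface of degree $q$ in $O(n^4\log q)$ steps. We prove this by a descending chain argument, as in \cite{EMO05} and \cite{BDH23}, counting translates of one component as in Philippon's zero estimates \cite{Phi86}. The count uses the strongly dense free subgroups of \cite{BGGT12}.

(b) The exceptional pairs lie on a hypersurface whose degree is far larger than $q$, so it may contain every point over $\Fq$. However, a pair that fails to escape from a hypersurface of slightly smaller degree is a point of very high multiplicity on it. Such points are rare.

(c) Comparing \eqref{eq:dim} with the size of a smaller orbit produces a commutator that halves $\rk(g-1)$. Since \eqref{eq:dim} holds for all $f$ at once, this step can be repeated without new randomness. Commutators are used for a similar purpose in \cite{BY17} and \cite{HMPQ19}.

(d) For small $q$ we borrow three ideas from \cite{EJ22}: exposing a random element one vector at a time, hitting a normal set by a second moment argument, and taking that set to consist of elements with a small power of small rank. Exposure only handles about $n$ occurrences of the random letter. We place arbitrary small powers of a second generator between those occurrences, which gives $q^{O(n)}$ usable words instead of $e^{O(n)}$.

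\section{Basic tools and preliminaries}

\subsection{Classical groups}\label{ss:groups}
Let $G$ be one of $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$, $\Omega^{\pm}_n(q)$ with $n$ even, or $\Omega_n(q)$ with $nq$ odd. Throughout, $n$ is larger than a suitable constant, and inequalities valid for large $n$ are used without comment. The group $G$ is quasisimple. Its natural module $V$ has dimension $n$ over a field $F$ with $Q$ elements, where $Q=q^2$ in the unitary case and $Q=q$ otherwise.

Let $\bG$ be the connected group $\SL_n$, $\SL_n$, $\Sp_n$ or $\SO_n$ over $\overline{\Fq}$, respectively. It has a Frobenius map $\Fr$ for which $G$ has index at most $2$ in $\bG^{\Fr}$. With $\delta=\dim\bG$, we have
\[n^2/3\leq\delta\leq n^2-1,\qquad |G|\leq q^{\delta}.\]
Every connected $\Fr$-stable closed subgroup $\mathbf H$ satisfies
\begin{equation}\label{eq:nori}
(q-1)^{\dim\mathbf H}\leq|\mathbf H^{\Fr}|\leq(q+1)^{\dim\mathbf H}
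\end{equation}
by \cite[Lem.~3.5]{Nor87}.

\subsection{Orbits and eigenspaces}
For $g\in\GL(V)$, put $\eig(g)=\max_{\lambda\in F}\dim\ker(g-\lambda)$.

\begin{lemma}\label{le:orbit}
Let $U\leq V$ have dimension $d\leq n/4$, and let $v\in V\setminus U$. Let $z$ be uniform in $G$. Conditionally on $z|_U$, the vector $zv$ takes any given value with probability at most $Q^{d+2-n}$.
\end{lemma}

\begin{proof}
We must show that the orbit of $v$ under the pointwise stabilizer of $U$ has at least $Q^{n-d-2}$ elements. For $\SL_n(q)$ the orbit is $V\setminus U$.

In the other cases, $U+\langle v\rangle$ lies in a non-degenerate subspace $U_1$ of dimension at most $2d+2$. Choose a hyperbolic pair $h,h'$ in $U_1^\perp$. For each of the $Q^{n-d-2}$ vectors $w\in U^\perp\cap\langle h,h'\rangle^\perp$, choose $\lambda$ so that $v'=v+w+h+\lambda h'$ has the same norm as $v$. The vectors $v'$ are distinct. They satisfy $v'-v\in U^\perp$, and they lie outside $U$ because $(v',h')\neq0$.

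By Witt's theorem, some isometry fixes $U$ pointwise and sends $v$ to $v'$. Composing it with a suitable isometry that is trivial on $U_1$, we may take it in $G$.
\end{proof}

\begin{lemma}\label{le:eig}
\begin{enumerate}[(i)]
\item For $1\leq j\leq n/4$ and $z$ uniform in $G$, we have $\PP(\eig(z)\geq j)\leq4Q^{-j^2/2+3j}$.
\item If $g\in G$ and $\eig(g)\leq n/2$, then $|g^G|\geq|G|^{1/20}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) There are at most $4Q^{j(n-j)}$ subspaces of dimension $j$, and fewer than $Q$ non-zero scalars. By Lemma~\ref{le:orbit}, $z$ acts on a given subspace as a given scalar with probability at most $\prod_{d<j}Q^{d+2-n}$. Now take a union bound.

(ii) Let $\dim U\leq n/4$. The number of $v$ for which $v$ and $gv$ are dependent modulo $U$ is at most $(Q+1)Q^{3n/4}<Q^n$. Hence there are $v_1,\dots,v_j$, with $j=\lfloor n/8\rfloor$, such that $v_1,gv_1,\dots,v_j,gv_j$ are independent. If $z$ commutes with $g$, then $z(gv_i)=g(zv_i)$ for all $i$. By Lemma~\ref{le:orbit}, this has probability at most $Q^{-j(3n/4-2)}\leq q^{-n^2/20}$.
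\end{proof}

Both ranges of $q$ will supply a measure of the following kind.

\begin{definition}
A probability measure $\nu$ on $G$ is \emph{diffuse} if independent samples $a,b$ from $\nu$ satisfy
\[\EE\,Q^{40\eig(a^{-1}b)}\leq q^{n/20}.\]
\end{definition}

\subsection{Characters and conjugacy classes}
We quote three results.
\begin{enumerate}[(C1)]
\item Every non-trivial irreducible character of $G$ has degree at least $q^{n/4}$ \cite{LS74}.
\item There is an absolute $c>0$ such that $|\chi(g)|\leq\chi(1)^{1-c\log|g^G|/\log|G|}$ for all $g\in G$ and all irreducible characters $\chi$ \cite[Thm.~A]{LT24}.
\item If $\mathcal K$ is a non-trivial conjugacy class of a finite simple group $\Gamma$, then $\mathcal K^j=\Gamma$ for some $j=O(\log|\Gamma|/\log|\mathcal K|)$ \cite[Thm.~1.1]{LS01}.
\end{enumerate}
By (C1), non-trivial classes of $G/Z(G)$ have at least $q^{n/4}$ elements, so we may take $j=O(n)$ in (C3). By (C1), (C2) and Lemma~\ref{le:eig}(ii), there is an absolute $c_1\in(0,1)$ such that
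\begin{equation}\label{eq:char}
|\chi(g)|/\chi(1)\leq q^{-c_1n}\qquad\text{whenever $\chi\neq1$ and $\eig(g)\leq n/2$.}
\end{equation}

\subsection{Maximal tori}\label{ss:tori}
Let $\widehat G$ be $\GL_n(q)$ or $\GU_n(q)$ in the linear and unitary cases, and $\bG^{\Fr}$ otherwise. Then $G$ is normal in $\widehat G$ and contains all unipotent elements. Its index divides $q-1$, $q+1$ or $2$.

Let $M\subseteq\widehat G$ be a union of conjugacy classes, such that membership in $M$ depends only on the semisimple part. By \cite[Thm.~1.3]{NP10}, which builds on work of Lehrer,
\begin{equation}\label{eq:tori}
\frac{|M|}{|\widehat G|}=\EE_w\frac{|M\cap T_w|}{|T_w|}.
\end{equation}
Here $w$ is uniform in the Weyl group and $T_w\leq\widehat G$ is the corresponding maximal torus.

We recall the standard description of $T_w$. Let $r=n$ in the linear and unitary cases, and $r=\lfloor n/2\rfloor$ otherwise. The element $w$ determines a uniformly random permutation $\sigma$ of $r$ points, and $T_w$ is a direct product of cyclic groups, one for each cycle of $\sigma$. A cycle of length $l$ gives a factor of order $q^l\pm1$, acting on its own summand of $V$, of dimension $l$ or $2l$. The eigenvalues of an element of this factor on that summand all have the same order as the element. The summands fill $V$, apart from a fixed line for $\Omega_n(q)$ with $n$ odd.

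\subsection{Degrees and multiplicities}
Let $R_D$ be the space of functions of degree at most $D$ on $\bG$. Including the entries of $g^{-1}$ among the coordinates, as is done for $\SL_n$ in \cite{BDH23}, makes inversion linear. We call $A\subseteq\bG$ \emph{$D$-dense} if no non-zero element of $R_D$ vanishes on $A$. We need two standard facts.
\begin{enumerate}[(D1)]
\item A subvariety of $\mathbb A^N$ defined by polynomials of degree at most $D$ has at most $D^N$ irreducible components \cite{Hei83}.
\item If $P$ is a non-zero polynomial in $N$ variables over $\overline{\Fq}$, then its average multiplicity at the points of $\Fq^N$ is at most $\deg(P)/q$ \cite[Lem.~8]{DKSS13}.
\end{enumerate}

\section{Escape from subvarieties}\label{se:escape}

In this section, $\varepsilon,n,q,k$ are as in Theorem~\ref{th:dim}. We first treat one well-chosen pair over a large field, and then pass to random pairs in $G$.

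Let $K\supseteq\overline{\Fq}$ be uncountable and algebraically closed. By \cite[Thm.~1.1]{BGGT12}, there are $\xi,\eta\in\bG(K)$ freely generating a free group in which any two non-commuting elements generate a Zariski-dense subgroup of $\bG$. (The one exception in that theorem has rank $2$.)

\begin{lemma}\label{le:generic}
No non-zero function of degree at most $q$ on $\bG(K)$ vanishes on $S(\xi,\eta)^k$.
\end{lemma}

\begin{proof}
Write $S=S(\xi,\eta)$ and $k_0=\lceil4n^2\log q\rceil$, so that $k=n^2k_0$. Suppose that such a function exists, and let $X\subsetneq\bG$ be its zero set. Define
\[X_j=\{g\in\bG:S^{jk_0}g\subseteq X\}\qquad(0\leq j\leq n^2).\]
These varieties decrease, contain $1$, and have dimension less than $\delta$. Hence $\dim X_j=\dim X_{j+1}$ for some $j<n^2$. Let $Y$ be a component of $X_{j+1}$ of that dimension. For every $a\in S^{k_0}$ we have $aY\subseteq X_j$, so $aY$ is a component of $X_j$.

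The stabilizer $H=\{h:hY=Y\}$ is a proper closed subgroup of $\bG$. Therefore $H\cap\langle\xi,\eta\rangle$ is abelian, and so cyclic. A cyclic subgroup of a free group has at most $4k_0+1$ elements of length at most $2k_0$. It follows that the number of distinct translates $aY$ is at least
\[3^{k_0}/(4k_0+1)\geq2^{k_0}>q^{2n^2}.\]

On the other hand, use the entries of $g$ and $g^{-1}$ as coordinates on $\mathbb A^{2n^2}$. Then $\bG$ is a connected component of a group defined by equations of degree at most $n\leq q$. Left translation preserves degrees, so $X_j$ has at most $q^{2n^2}$ components by (D1). This is a contradiction.
\end{proof}

To apply (D2), we need to cover $\bG$ by an affine space. We do so by multiplying conjugates of a line until the dimension stops growing, in the manner of \cite[\S4]{BDH23}.

\begin{lemma}\label{le:param}
There is a dominant morphism $\varphi:\mathbb A^\delta\to\bG$ with $\varphi(\Fq^\delta)\subseteq G$, such that the entries of $\varphi(t)$ and $\varphi(t)^{-1}$ have degree at most $\delta$ in $t$.
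\end{lemma}

\begin{proof}
Take a long root subgroup $\{1+tN:t\in\Fq\}$ of $G$, where $N^2=0$. Then $L=\{1+tN:t\in\overline{\Fq}\}$ is an $\Fr$-stable subgroup of $\bG$. Let $\mathbf H$ be the closed subgroup generated by the conjugates $L^g$, $g\in G$. It is connected and $\Fr$-stable, and it contains $G$ because $G$ is quasisimple. As $q\geq n^{40}$, \eqref{eq:nori} gives
\[(q+1)^{\dim\mathbf H}\geq|G|\geq\tfrac12(q-1)^\delta>(q+1)^{\delta-1}.\]
Thus $\mathbf H=\bG$.

Let $Z\subsetneq\bG$ be irreducible and closed, with $1\in Z$. If $\dim\overline{ZL^g}=\dim Z$ for all $g\in G$, then $ZL^g=Z$ for all such $g$, and so $Z\supseteq\mathbf H$, which is false. Starting from $Z=\{1\}$, we therefore find $g_1,\dots,g_\delta\in G$ such that $L^{g_1}\cdots L^{g_\delta}$ is dense in $\bG$. Put $\varphi(t)=\prod_i(1+t_iN)^{g_i}$.
\end{proof}

\begin{proposition}\label{pr:escape}
Let $D_0=\lfloor q^{1-\varepsilon/2}\rfloor$, and let $x,y$ be independent and uniform in $G$. Then $S(x,y)^k$ is $D_0$-dense with probability at least $1-q^{-\varepsilon/4}$.
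\end{proposition}

\begin{proof}
Put $h(D)=\dim R_D$ and $J=\lceil2n^2\log_2q\rceil+1$. Then $JD_0<q$, so $h(JD_0)\leq q^{2n^2}<2^J$. Since $h(0)=1$, there is a positive multiple $D\leq JD_0$ of $D_0$ with
\begin{equation}\label{eq:hilb}
h(D)\leq2h(D-D_0).
\end{equation}

For $(x,y)\in\bG^2$, let $\kappa(x,y)$ be the dimension of the space of elements of $R_D$ that vanish on $S(x,y)^k$. Form the matrix with entries $f_i(w(x,y))$, where $f_i$ runs over a basis of $R_D$ and $w$ over the words of length at most $k$. Its rank is $h(D)-\kappa(x,y)$. By Lemma~\ref{le:generic}, some $h(D)\times h(D)$ minor $\Delta$ is not identically zero on $\bG^2$.

Fix $x_0,y_0\in G$, and substitute $x=x_0\varphi(t)$, $y=y_0\varphi(t')$. This substitution is dominant, so $\Delta$ becomes a non-zero polynomial in $(t,t')$. Its degree is at most $h(D)Dk\delta$. The determinant of a polynomial matrix vanishes at each point to order at least the corank there. Hence, by (D2), the average of $\kappa(x,y)$ over $(t,t')\in\Fq^{2\delta}$ is at most $h(D)Dk\delta/q$.

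Now let $x_0,y_0$ be independent and uniform in $G$. For each fixed $(t,t')$, the pair $(x,y)$ is then uniform in $G^2$. Thus
\[\EE\,\kappa(x,y)\leq h(D)Dk\delta/q.\]

If a non-zero $f\in R_{D_0}$ vanishes on $S(x,y)^k$, then so does all of $fR_{D-D_0}$. As $\bG$ is irreducible, this space has dimension $h(D-D_0)$, so $\kappa(x,y)\geq h(D)/2$ by \eqref{eq:hilb}. By Markov's inequality, the probability of this is at most
\[2JD_0k\delta/q=O\bigl(n^8(\log q)^2q^{-\varepsilon/2}\bigr),\]
which is at most $q^{-\varepsilon/4}$ because $n^8\leq q^{\varepsilon/5}$.
\end{proof}

\section{Dimensional estimates}\label{se:dim}

\subsection{Images}

\begin{proof}[Proof of Theorem~\ref{th:dim}]
By Proposition~\ref{pr:escape}, we may assume that $A$ is $D_0$-dense. Let $d=\dim\overline{f(\bG)}$; we may suppose $1\leq d\leq n^2$. Some $d$ coordinates of $f$ are algebraically independent on $\bG$. The polynomials of degree at most $D_0$ in these coordinates form a subspace of $R_{D_0}$ of dimension $\binom{D_0+d}{d}$. By density, this subspace injects into the space of functions on $f(A)$. Hence
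\[|f(A)|\geq\binom{D_0+d}{d}\geq(D_0/n^2)^d\geq q^{(1-\varepsilon)d}.\qedhere\]
\end{proof}

From now on we fix
\[\varepsilon=10^{-8},\qquad C_0=40/\varepsilon.\]
In the rest of this section, $A=A^{-1}\subseteq G$ is any set satisfying \eqref{eq:dim} for all $f$ as in Theorem~\ref{th:dim}. Taking $f$ to be the inclusion of $\bG$ in the space of matrices, we get
\begin{equation}\label{eq:size}
|A|\geq q^{(1-\varepsilon)\delta}\geq q^{-\varepsilon n^2}|G|.
\end{equation}

\subsection{Inductive process}

\begin{lemma}\label{le:halve}
Let $g\in G$ and $m=\rk(g-1)$, with $20\leq m\leq n/100$. Then there is $b\in A^2$ such that
\[1\leq\rk(bgb^{-1}g^{-1}-1)\leq m/2.\]
\end{lemma}

\begin{proof}
Write $N=g-1$. Let $W\leq V$ be the image of $N$, and let $W'\leq V^*$ be the annihilator of $\ker N$. Choose bases $w_1,\dots,w_m$ of $W$ and $\phi_1,\dots,\phi_m$ of $W'$. When $G$ preserves a form we have $\ker N=W^\perp$, and we take $\phi_i=(\,\cdot\,,w_i)$. Put $m'=\lceil3m/4\rceil\leq4m/5$, and define
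\[f(a)=(aw_i,\ \phi_i\circ a^{-1})_{i\leq m},\qquad f'(a)=(aw_i,\ \phi_i\circ a^{-1})_{i\leq m'}.\]

Let $\theta=2$ in the linear and unitary cases, and $\theta=1$ otherwise. If $G$ preserves a form and $a\in G$, then $aw_i$ determines $\phi_i\circ a^{-1}$. So in every case
\begin{equation}\label{eq:small}
|f'(A)|\leq q^{\theta m'n}.
\end{equation}

Next we bound the dimension of $f(\bG)$. Suppose first that $\bG=\SL_n$. Then $f(\bG)$ consists of all systems of $m$ independent vectors and $m$ independent covectors with the pairings $\phi_i(w_j)$. If $\bG$ is symplectic or orthogonal, then by Witt's theorem the orbit of $(w_i)$ consists of all independent $m$-tuples isometric to it. In each case we have a non-empty open subset of a variety defined by at most $m^2$ equations in $\theta mn$ variables. Thus \eqref{eq:dim} gives
\begin{equation}\label{eq:big}
|f(A)|\geq q^{(1-\varepsilon)(\theta mn-m^2)}\geq q^{0.98\,\theta mn}.
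\end{equation}

Let $a,a'\in A$ lie in the same fibre of $f'$, and put $b=a^{-1}a'$. Then $b$ fixes $w_i$ and $\phi_i$ for $i\leq m'$. Both terms on the right of
\[bgb^{-1}-g=(b-1)Nb^{-1}+N(b^{-1}-1)\]
therefore have rank at most $m-m'$. Hence $\rk(bgb^{-1}g^{-1}-1)\leq m/2$.

It remains to see that some such $b$ does not commute with $g$. Suppose that all of them do. Then $aga^{-1}$ is constant on each fibre of $f'|_A$, and so are the images of $W$ and $W'$ under $a$. Consequently $f$ takes at most $Q^{2m^2}\leq q^{4m^2}$ values on each fibre. By \eqref{eq:small},
\[|f(A)|\leq q^{\theta m'n+4m^2}\leq q^{0.84\,\theta mn},\]
contradicting \eqref{eq:big}.
\end{proof}

\begin{proposition}\label{pr:large}
The uniform measure on $A$ is diffuse. Moreover, if $1\in A$, then $A^{6n}$ contains an element $g$ with $1\leq\rk(g-1)\leq20$.
\end{proposition}

\begin{proof}
Let $a,b$ be independent and uniform in $A$, and let $j=\lceil n/2000\rceil$. By \eqref{eq:size} and Lemma~\ref{le:eig}(i),
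\[\PP(\eig(a^{-1}b)\geq j)\leq4q^{\varepsilon n^2}Q^{-j^2/2+3j}\leq Q^{-40n}.\]
Therefore $\EE\,Q^{40\eig(a^{-1}b)}\leq Q^{40(j-1)}+1\leq q^{n/25}+1\leq q^{n/20}$.

For the second claim, let $H\leq G$ be a classical group of the same kind acting on a direct summand of $V$, and trivially on a complement. We take the summand to have dimension $\lfloor n/100\rfloor$ or $\lfloor n/100\rfloor-1$, and to be non-degenerate if there is a form. Then $|H|\geq q^{n^2/10^5}$, so $|A|>[G:H]$ by \eqref{eq:size}. Two elements of $A$ lie in the same left coset of $H$. This gives $g\in A^2$ with $1\leq\rk(g-1)\leq n/100$.

Now apply Lemma~\ref{le:halve} repeatedly until the rank falls below $20$. There are at most $\log_2n$ steps. Each step replaces the length $l$ of our element, as a word in $A$, by at most $2l+4$. So $l+4$ at most doubles each time, and the final length is at most $6n$.
\end{proof}

\section{Small fields}\label{se:small}

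In this section we assume that $q<n^{C_0}$. Thus any fixed power of $q$ is an acceptable word length.

\subsection{Powers of one generator}

\begin{lemma}\label{le:powers}
Let $y$ be uniform in $G$. With probability at least $1-1/n$, we have $\eig(y^j)\leq n/4000$ for all $1\leq j\leq q^{10^8}$.
\end{lemma}

\begin{proof}
Let $R=q^{10^8}Q=n^{O(1)}$. If $\mu$ is an eigenvalue of $y$ and $\mu^j\in F$, then $\mu$ has order at most $R$. So it suffices to bound by $n/4000$ the number of eigenvalues of $y$ of order at most $R$, counted with multiplicity. We estimate the proportion of elements of $\widehat G$ for which this fails, using \eqref{eq:tori}.

Put $l_0=\lceil\log^2n\rceil$. A cyclic group has at most $R^2$ elements of order at most $R$. Hence the cycles of $\sigma$ of length at least $l_0$ contribute no such eigenvalue, except with probability at most $nR^2/(2^{l_0}-1)$.

The expectation of $2$ raised to the number of cycles of $\sigma$ is $r+1$. So, except with probability at most $(n+1)2^{-n/\log^3n}$, there are at most $n/\log^3n$ cycles. The shorter cycles and the possible fixed line then account for at most $2l_0n/\log^3n+1\leq n/4000$ eigenvalues.

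Both exceptional probabilities are smaller than any fixed negative power of $n$. Passing from $\widehat G$ to $G$ multiplies them by at most $q+1$.
\end{proof}

\subsection{Words with coefficients}

\begin{proposition}\label{pr:words}
Let $y$ satisfy the conclusion of Lemma~\ref{le:powers}, and let $z$ be uniform in $G$. With probability at least $1-2q^{-n/100}$, there is a diffuse measure supported on $S(y,z)^L$, where $L=nq^{10^8}$.
\end{proposition}

\begin{proof}
Let $\mathcal C=\{y^j:1\leq j\leq q^{10^8}\}$. These powers are distinct, and $\eig(c^{-1}c')\leq\kappa:=n/4000$ for distinct $c,c'\in\mathcal C$. Put $\ell=\lfloor n/10^6\rfloor$. For $\mathbf c\in\mathcal C^\ell$, define
\[u_{\mathbf c}=zc_\ell\,zc_{\ell-1}\cdots zc_1\in S(y,z)^L.\]
We claim that
\begin{equation}\label{eq:claim}
\EE_z\,Q^{40\eig(u_{\mathbf c}^{-1}u_{\mathbf c'})}\leq q^{n/25}\qquad\text{if }\mathbf c\neq\mathbf c'.
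\end{equation}
This suffices. Indeed, let $\nu$ be the distribution of $u_{\mathbf c}$ for uniform $\mathbf c$. The terms with $\mathbf c=\mathbf c'$ contribute $Q^{40n}|\mathcal C|^{-\ell}\leq1$ to the expectation in the definition of a diffuse measure. So that expectation has mean at most $q^{n/25}+1$ over $z$, and Markov's inequality applies.

To prove \eqref{eq:claim}, write $u=u_{\mathbf c}$ and $u'=u_{\mathbf c'}$. Removing a common right factor from the two words replaces $u^{-1}u'$ by a conjugate. We may thus assume that $c_1\neq c_1'$, and that both words have $\ell'\leq\ell$ syllables.

Let $v_1,\dots,v_{40}$ be independent uniform vectors of $V$. Let $\mathcal E_i$ be the event that $uv_i$ and $u'v_i$ are linearly dependent. Given $z$, each $\mathcal E_i$ has probability at least $Q^{\eig(u^{-1}u')-n}$, so
\begin{equation}\label{eq:events}
\EE_z\,Q^{40\eig(u^{-1}u')}\leq Q^{40n}\,\PP(\mathcal E_1\cap\dots\cap\mathcal E_{40}).
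\end{equation}

We treat $i=1,\dots,40$ in turn, revealing $v_i$ and then the values of $z$ needed to compute $uv_i$ and $u'v_i$. At all times, $z$ is known on a subspace of dimension at most $80\ell\leq n/4$. Let $U$ be this subspace just before stage $i$. Define
\[a_1=c_1v_i,\qquad b_1=c_1'v_i,\qquad a_{s+1}=c_{s+1}za_s,\qquad b_{s+1}=c'_{s+1}zb_s\]
for $1\leq s\leq\ell'$, with $c_{\ell'+1}=c'_{\ell'+1}=1$. The last two vectors are $uv_i$ and $u'v_i$. Hence, if $\mathcal E_i$ occurs, the sequence $a_1,b_1,a_2,b_2,\dots$ is linearly dependent modulo $U$. We compute the vectors in this order and consider the first dependence.

Every non-zero combination of $c_1$ and $c_1'$ has a kernel of dimension at most $\kappa$. So $a_1,b_1$ are dependent modulo $U$ with probability at most $(Q+1)Q^{80\ell+\kappa-n}$.

Each later vector comes from evaluating $z$ at $a_s$ or $b_s$. If no dependence has yet occurred, that argument lies outside the subspace on which $z$ is known. By Lemma~\ref{le:orbit}, the new vector takes any given value with probability at most $Q^{80\ell+2-n}$. The span of $U$ and the preceding vectors has at most $Q^{80\ell+2}$ elements. Altogether, conditionally on the earlier stages,
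\[\PP(\mathcal E_i)\leq(Q+1)Q^{80\ell+\kappa-n}+2\ell Q^{160\ell+4-n}\leq Q^{\kappa+170\ell-n}.\]
The right side of \eqref{eq:events} is therefore at most $q^{80(\kappa+170\ell)}\leq q^{n/25}$.
\end{proof}

\subsection{An element with a large fixed space}
Recall the constant $c_1$ from \eqref{eq:char}.

\begin{lemma}\label{le:M}
There is a positive integer $E\leq n^{O(1)}$ such that the set
\[M=\{g\in G:1\leq\rk(g^E-1)\leq10\}\]
has at least $q^{-c_1n/2}|G|$ elements.
\end{lemma}

\begin{proof}
Let $d$ be the least integer not divisible by $5$ with $d\geq6+(4/c_1)\log_qn$. Let $p^e$ be the least power of the characteristic that is at least $n$. Put $E=p^e(q^{2d}-1)$. Since $q^d\leq q^8n^{4/c_1}$, we have $E\leq n^{O(1)}$. The $E$-th power of a unipotent element is trivial, so \eqref{eq:tori} applies to $M$.

Consider permutations $\sigma$ with one $5$-cycle, $a=\lfloor(r-5)/d\rfloor$ cycles of length $d$, and $b<d$ fixed points. They have probability
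\[\frac{1}{5\,d^a\,a!\,b!}\geq\frac{n^{-n/d}}{5\,d^d}\geq2q^{-c_1n/2},\]
because $n^{n/d}\leq q^{c_1n/4}$ and $d=O(\log n)$.

Let $T$ be a corresponding torus. The exponent $E$ kills all its cyclic factors except the one of order $q^5\pm1$. Hence $\rk(t^E-1)\leq10$ for all $t\in T$. By Zsigmondy's theorem, the order of that factor has a prime divisor $s$ modulo which $q$ has order $5$ or $10$. This prime divides neither $E$ nor $[\widehat G:G]$. So $T\cap G$ contains an element of order $s$, and this element is not killed by $E$.

The elements killed by $E$ thus form a proper subgroup of $T\cap G$, and
\[|M\cap T|\geq\tfrac12|T\cap G|\geq|T|/(2[\widehat G:G]).\]
The lemma now follows from \eqref{eq:tori}.
\end{proof}

\begin{proposition}\label{pr:hit}
Let $\nu$ be diffuse, and let $x$ be uniform in $G$. With probability at least $1-2q^{-c_1n/2}$, there is an $a$ in the support of $\nu$ with $xa\in M$.
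\end{proposition}

\begin{proof}
Let $a,b$ be independent samples from $\nu$. By Markov's inequality, $\eig(a^{-1}b)>n/2$ has probability at most $q^{-n}$. So \eqref{eq:char} gives $\EE|\chi(a^{-1}b)|/\chi(1)\leq2q^{-c_1n}$ for every $\chi\neq1$.

Put $\mu=|M|/|G|$, and expand $1_M=\sum_\chi\alpha_\chi\chi$, so that $\sum_\chi|\alpha_\chi|^2=\mu$. The random variable $X(x)=\EE_a1_M(xa)$ has mean $\mu$. By the orthogonality relations, its variance is
\[\sum_{\chi\neq1}|\alpha_\chi|^2\,\frac{\EE\,\chi(a^{-1}b)}{\chi(1)}\leq2q^{-c_1n}\mu.\]
By Chebyshev's inequality and Lemma~\ref{le:M}, $\PP(X=0)\leq2q^{-c_1n}/\mu\leq2q^{-c_1n/2}$.
\end{proof}

\section{Diameter bounds}\label{se:diam}

\subsection{Reaching a conjugacy class}
The next step is the same for all $q$.

\begin{proposition}\label{pr:class}
Let $\nu$ be a diffuse measure with support $B$, and let $x$ be uniform in $G$. There is $j=O(n\log q)$ such that the following holds with probability at least $1-4q^{-n/10}$. For every $g\in G$ with $\rk(g-1)\leq20$, every conjugate of $g$ has the form $hgh^{-1}$ with $h\in(BxB)^j$.
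\end{proposition}

\begin{proof}
Let $\rho$ be the permutation representation of $G$ on $\mathcal X=V^{20}\times(V^*)^{20}$. An element $g$ has $Q^{40\dim\ker(g-1)}$ fixed points on $\mathcal X$. As $\nu$ is diffuse, the operator $P=\EE_{a\sim\nu}\,\rho(a)$ satisfies
\[\|P\|_{\HS}^2=\EE\operatorname{tr}\rho(a^{-1}b)\leq q^{n/20}.\]

Write $\rho=\bigoplus_\pi\pi^{\oplus m_\pi}$ with $\pi$ irreducible, and let $P_\pi=\EE_{a\sim\nu}\,\pi(a)$. By Schur orthogonality and (C1),
\[\EE_x\sum_{\pi\neq1}m_\pi\|P_\pi\pi(x)P_\pi\|_{\HS}^2=\sum_{\pi\neq1}m_\pi\frac{\|P_\pi\|_{\HS}^4}{\dim\pi}\leq\frac{\|P\|_{\HS}^4}{q^{n/4}}\leq q^{-n/10}.\]
So, with the stated probability, $T=P\rho(x)P$ has norm at most $1/2$ on the orthogonal complement of the $G$-invariant functions. It is the identity on those functions.

Take $j$ least with $2^j>|\mathcal X|$. If $\omega,\omega'$ lie in the same $G$-orbit $\mathcal O\subseteq\mathcal X$, then the corresponding entry of $T^j$ is at least $1/|\mathcal O|-2^{-j}>0$. Hence some element of $(BxB)^j$ sends $\omega$ to $\omega'$.

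Finally, write $g=1+\sum_{i\leq20}w_i\otimes\phi_i$, allowing zero terms. The conjugate $hgh^{-1}$ depends only on the image under $h$ of the point $((w_i),(\phi_i))\in\mathcal X$.
\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{th:classical}
Let $G$ be as in \S\ref{ss:groups}, with $n$ larger than an absolute constant. Let $x,y,z$ be independent and uniform in $G$, and let $S$ be the image of $S(x,y,z)$ in $\Gamma=G/Z(G)$.
\begin{enumerate}[(i)]
\item If $q\geq n^{C_0}$, then $\diam(\Gamma,S)=O(n^6\log^2q)$ with probability $1-O(q^{-\varepsilon/4})$.
\item If $q<n^{C_0}$, then $\diam(\Gamma,S)\leq n^{O(1)}$ with probability $1-O(1/n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) With the required probability, $A=S(x,y)^k$ satisfies the conclusion of Theorem~\ref{th:dim}, where $k=O(n^4\log q)$. By Proposition~\ref{pr:large}, the uniform measure on $A$ is diffuse, and there is a word $g$ of length at most $6nk$ with $1\leq\rk(g-1)\leq20$. In particular, $g$ is not central.

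Apply Proposition~\ref{pr:class} with $z$ as the new random element. Every conjugate of $g$ then has length $O(nk\log q)$. By (C3), every element of $\Gamma$ is a product of $O(n)$ images of such conjugates.

(ii) Choose first $y$ and then $z$. By Lemma~\ref{le:powers} and Proposition~\ref{pr:words}, with probability $1-O(1/n)$ there is a diffuse measure $\nu$ supported on words in $y,z$ of length $L=n^{O(1)}$.

Now choose $x$. With probability $1-O(1/n)$, the conclusions of Propositions~\ref{pr:hit} and~\ref{pr:class} both hold. The first gives an element $g=(xa)^E$ of length $n^{O(1)}$ with $1\leq\rk(g-1)\leq10$. The second holds for all elements of small rank simultaneously, so it applies to $g$ even though $g$ depends on $x$. Thus every conjugate of $g$ has length $n^{O(1)}$, and (C3) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By the classification of finite simple groups, a large enough $\Gamma$ is alternating, of Lie type of bounded rank, or of the form $G/Z(G)$ with $G$ as in Theorem~\ref{th:classical}.

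For alternating groups, two random elements already give a diameter polynomial in the degree, with probability tending to $1$ \cite{BH05}.

In bounded rank, two random elements generate $\Gamma$ with probability tending to $1$ \cite{KL90,LS95}, and every generating set satisfies \eqref{eq:babai} \cite{BGT11,PS16}.

In the remaining case, $\log|\Gamma|$ is comparable to $n^2\log q$, and uniform elements of $G$ project to uniform elements of $\Gamma$. Both bounds in Theorem~\ref{th:classical} are then at most a fixed power of $\log|\Gamma|$. As $|\Gamma|\to\infty$, we have $q\to\infty$ in case (i) and $n\to\infty$ in case (ii), so the probabilities tend to $1$.
\end{proof}

\section{Concluding remarks}\label{se:concl}

\subsection{Two generators}
In both ranges of $q$, two generators produce a diffuse measure, and the third has to be independent of that measure. Over large fields it is used only in Proposition~\ref{pr:class}. Over small fields it is also needed in Proposition~\ref{pr:hit}. We do not know how to replace it by a word in the other two, uniformly in $n$ and $q$.

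\subsection{Mixing and expansion}
The lazy random walk on a Cayley graph of bounded valency has spectral gap at least a constant times the inverse square of the diameter. So Theorem~\ref{th:main} also shows that, for most triples, this walk mixes in time $(\log|\Gamma|)^{O(1)}$. Our argument does not give a gap bounded below independently of the rank. Proposition~\ref{pr:escape} controls the linear span of a ball, and that span does not detect whether some exponentially small proportion of the words is concentrated on a small set.

\begin{thebibliography}{BGGT15}

\bibitem[BH05]{BH05} L.~Babai and T.~P.~Hayes, Near-independence of permutations and an almost sure polynomial bound on the diameter of the symmetric group, \emph{Proc. 16th ACM-SIAM Symposium on Discrete Algorithms} (2005).

\bibitem[BS92]{BS92} L.~Babai and \'A.~Seress, On the diameter of permutation groups, \emph{European J. Combin.} 13 (1992).

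\bibitem[BDH21]{BDH21} J.~Bajpai, D.~Dona and H.~A.~Helfgott, Growth estimates and diameter bounds for untwisted classical groups, arXiv:2110.02942.

\bibitem[BDH23]{BDH23} J.~Bajpai, D.~Dona and H.~A.~Helfgott, New dimensional estimates for subvarieties of linear algebraic groups, arXiv preprint (2023).

\bibitem[BY17]{BY17} A.~Biswas and Y.~Yang, A diameter bound for finite simple groups of large rank, \emph{J. Lond. Math. Soc.} 95 (2017).

\bibitem[BGGT12]{BGGT12} E.~Breuillard, B.~Green, R.~Guralnick and T.~Tao, Strongly dense free subgroups of semisimple algebraic groups, \emph{Israel J. Math.} 192 (2012).

\bibitem[BGGT15]{BGGT15} E.~Breuillard, B.~Green, R.~Guralnick and T.~Tao, Expansion in finite simple groups of Lie type, \emph{J. Eur. Math. Soc.} 17 (2015).

\bibitem[BGT11]{BGT11} E.~Breuillard, B.~Green and T.~Tao, Approximate subgroups of linear groups, \emph{Geom. Funct. Anal.} 21 (2011).

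\bibitem[DKSS13]{DKSS13} Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan, Extensions to the method of multiplicities, with applications to Kakeya sets and mergers, \emph{SIAM J. Comput.} 42 (2013).

\bibitem[Ebe24]{Ebe24} S.~Eberhard, Diameter of classical groups generated by transvections, \emph{J. Algebra} 653 (2024).

\bibitem[EJ22]{EJ22} S.~Eberhard and U.~Jezernik, Babai's conjecture for high-rank classical groups with random generators, \emph{Invent. Math.} 227 (2022).

\bibitem[EMST26]{EMST26} S.~Eberhard, E.~Maini, L.~Sabatini and G.~Tracey, Diameter bounds for arbitrary finite groups and applications, arXiv:2604.15303.

\bibitem[EMO05]{EMO05} A.~Eskin, S.~Mozes and H.~Oh, On uniform exponential growth for linear groups, \emph{Invent. Math.} 160 (2005).

\bibitem[HMPQ19]{HMPQ19} Z.~Halasi, A.~Mar\'oti, L.~Pyber and Y.~Qiao, An improved diameter bound for finite simple groups of Lie type, \emph{Bull. Lond. Math. Soc.} 51 (2019).

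\bibitem[Hei83]{Hei83} J.~Heintz, Definability and fast quantifier elimination in algebraically closed fields, \emph{Theoret. Comput. Sci.} 24 (1983).

\bibitem[Hel08]{Hel08} H.~A.~Helfgott, Growth and generation in $\SL_2(\mathbb Z/p\mathbb Z)$, \emph{Ann. of Math.} 167 (2008).

\bibitem[HSZ15]{HSZ15} H.~A.~Helfgott, \'A.~Seress and A.~Zuk, Random generators of the symmetric group: diameter, mixing time and spectral gap, \emph{J. Algebra} 421 (2015).

\bibitem[KL90]{KL90} W.~M.~Kantor and A.~Lubotzky, The probability of generating a finite classical group, \emph{Geom. Dedicata} 36 (1990).

\bibitem[LS74]{LS74} V.~Landazuri and G.~M.~Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, \emph{J. Algebra} 32 (1974).

\bibitem[LP11]{LP11} M.~Larsen and R.~Pink, Finite subgroups of algebraic groups, \emph{J. Amer. Math. Soc.} 24 (2011).

\bibitem[LT24]{LT24} M.~Larsen and P.~H.~Tiep, Uniform character bounds for finite classical groups, \emph{Ann. of Math.} 200 (2024).

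\bibitem[LS95]{LS95} M.~W.~Liebeck and A.~Shalev, The probability of generating a finite simple group, \emph{Geom. Dedicata} 56 (1995).

\bibitem[LS01]{LS01} M.~W.~Liebeck and A.~Shalev, Diameters of finite simple groups: sharp bounds and applications, \emph{Ann. of Math.} 154 (2001).

\bibitem[NP10]{NP10} A.~C.~Niemeyer and C.~E.~Praeger, Estimating proportions of elements in finite groups of Lie type, \emph{J. Algebra} 324 (2010).

\bibitem[Nor87]{Nor87} M.~V.~Nori, On subgroups of $\GL_n(\mathbb F_p)$, \emph{Invent. Math.} 88 (1987).

\bibitem[Phi86]{Phi86} P.~Philippon, Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs, \emph{Bull. Soc. Math. France} 114 (1986).

\bibitem[PS16]{PS16} L.~Pyber and E.~Szab\'o, Growth in finite simple groups of Lie type, \emph{J. Amer. Math. Soc.} 29 (2016).

\end{thebibliography}
\end{document}
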